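\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assumption}{Standing assumptions}

\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\P{{\mathcal P}}
\def\C{{\mathcal C}}
\def\A{{\mathcal A}}
\def\D{{\mathcal D}}
\def\W{{\mathcal W}}
\def\En{{\mathcal E}}
\def\mm{{\mathsf m}}
\def\nn{{\mathsf n}}
\def\dd{{\mathsf d}}
\def\id{{\mathrm{id}}}
\def\dv{\operatorname{div}}

\title[A label-state approach to the interchange process]{A label-state approach to large deviations and heat kernel asymptotics for the interchange process}
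\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the interchange process on a box of side $N$, at times between the ballistic scale $N$ and the diffusive scale $N^2$. In one dimension, Kotowski and Vir\'ag proved a large deviation upper bound for the empirical measure of trajectories, with the Dirichlet energy as rate. Their matching lower bound covers only regular solutions of the incompressible Euler equations. We prove the full large deviation principle, with no regularity assumption and in every dimension. In dimension two and higher, finite rate forces the mean current to vanish, which is stronger than incompressibility. The main idea is to treat a frozen label as part of the state of each particle, as Lacker and Soret did for graphon games. In one dimension we also obtain a pointwise Varadhan formula on the symmetric group: for $N\ll t\ll N^2/\log N$, the probability of any given permutation at time $t$ is $\exp(-(\A+o(1))N^3/t)$, where $\A$ is Brenier's least action. This counts, to leading exponential order, the long words in adjacent transpositions with a prescribed product.
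\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the rare events of the \emph{interchange process}, in which distinct particles fill the sites of a graph and the two particles on each edge trade places at the rings of a Poisson clock. On a path with $N$ sites, this is the random walk on $S_N$ generated by adjacent transpositions. At times much smaller than $N^2$, a typical particle has not moved on the macroscopic scale. It is natural to ask how unlikely it is that the particles instead follow a prescribed family of trajectories, or arrive at a prescribed permutation.

The main work on this question is by Kotowski and Vir\'ag \cite{KV}, who were motivated by random sorting networks \cite{AHRV,Dauvergne}. They consider the path at times $N^\alpha$, $1<\alpha<2$, and prove a large deviation upper bound for the empirical measure of trajectories. The rate is the Dirichlet energy on the permuton processes of \cite{RVV}, which is also the action in Brenier's relaxed formulation of incompressible fluids \cite{Brenier89}. They prove a matching lower bound at laws which are sufficiently regular generalized solutions of the Euler equations. This is enough to count the long words whose product is macroscopically close to the reverse permutation. However, Euler solutions are critical points of the energy, and so they form a very special class. To our knowledge it has remained open whether the lower bound holds in general, and hence whether there is a large deviation principle at all.

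More is known at the diffusive scale. Large deviations for exclusion processes go back to \cite{KOV} for the density and to \cite{QRV} for the trajectories. In the continuum, an entropic version of Brenier's problem was introduced in \cite{ACLZ}, and its small noise limit was found in \cite{BM}. These results do not cover the particle system at shorter times.

Our first goal is to prove the full large deviation principle. We do so in every dimension, and at every time scale strictly between $N$ and $N^2$. In one dimension the rate function is that of \cite{KV}. In higher dimensions the direct analogue is false: a swap carries no net mass across an edge, and this survives in the limit as a constraint of zero mean current.

The idea comes from the work of Lacker and Soret \cite{LS} on graphon games. They describe a heterogeneous population by the joint law of a \emph{label} and a \emph{state}, regarding the label as a state coordinate which never moves. A feedback control for this pair is then handed out to the members of a large finite system, each using its own label. We apply the same scheme with a label that approximately records the entire trajectory a particle is meant to follow. An arbitrary law on paths, Markovian or not, is thereby replaced by a feedback velocity $v(t,u,x)$ and a density $\rho(t,u,x)$. These solve a linear system with no derivatives in the label $u$, and can be smoothed without raising the energy. This replaces the device in \cite{KV} of colors which evolve along an Euler flow. Labels also shorten the upper bound, because guessing the label of every particle has negligible cost at our scales. We use no theorem from \cite{LS}, and we note that densities indexed by a label appear in fluid mechanics already in \cite{Brenier99,AF}.

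Our second goal is to pass from neighborhoods to single permutations. We show that the heat kernel on $S_N$ satisfies an analogue of Varadhan's formula \cite{Varadhan}, uniformly over all $N!$ permutations, with Brenier's action in the role of the squared distance. The new ingredient is a Harnack inequality in terms of the distribution function of the label-state law. As a consequence, we find the number of words of length $L$, for $N^2\ll L\ll N^3/\log N$, whose product is \emph{exactly} a given permutation.

Several of our tools are classical. The form of the tilted jump rates is that of \cite{KV}. We use the one-block estimate of \cite{GPV}, the relative entropy method of Yau \cite{Yau}, and a weighted $L^2$ estimate in the manner of Davies \cite{Davies}. The Harnack inequality uses the monotone coupling of card shuffles \cite{Wilson,BBHM,Lacoin} and G\"artner's exponential transform \cite{Gartner}, which is applied to mixing times in a similar way in \cite{LL}. We prove the versions that we need.

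Section \ref{se:flows} introduces the limiting objects, and Section \ref{se:main} states the results.

\subsection*{Common notation}
Let $[n]=\{1,\dots,n\}$. For a metric space $E$, let $\P(E)$ be the set of Borel probability measures, and write $\langle\mu,f\rangle=\int f\,d\mu$. When $E$ is bounded, complete and separable, so is $\P(E)$ under the $1$-Wasserstein distance $\W$, which metrizes weak convergence. Relative entropy is denoted by $H(\cdot\,|\,\cdot)$. We often use the entropy inequality
\begin{equation}\label{eq:entropy}
\langle\mu,f\rangle\le H(\mu\,|\,\nu)+\log\langle\nu,e^f\rangle .
\end{equation}
The coordinates of a vector $v\in\R^d$ are $v^1,\dots,v^d$. Constants $C,c>0$ may change from line to line and never depend on $N$.

\section{Flows and permutons}\label{se:flows}

\subsection{Energy and balance}
Let $\Lambda=[0,1]^d$, and give $\C=C([0,1];\Lambda)$ the supremum distance. The \emph{energy} of $\Pi\in\P(\C)$ is
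\[
\En(\Pi)=\int_\C\frac12\int_0^1|\dot\gamma_t|^2\,dt\,\Pi(d\gamma),
\]
where the inner integral is infinite if $\gamma\notin H^1$.

\begin{definition}
A law $\Pi\in\P(\C)$ is \emph{balanced} if $\En(\Pi)<\infty$, if $\gamma_0$ is uniform on $\Lambda$ under $\Pi$, and if
\begin{equation}\label{eq:balance}
\int_\C\int_0^1\phi(t,\gamma_t)\cdot\dot\gamma_t\,dt\,\Pi(d\gamma)=0
\end{equation}
for all smooth $\phi:[0,1]\times\Lambda\to\R^d$. Set $I(\Pi)=\En(\Pi)$ if $\Pi$ is balanced, and $I(\Pi)=\infty$ otherwise.
\end{definition}

Taking $\phi(t,x)=\chi(t)\nabla f(x)$ shows that a balanced law is \emph{incompressible}, meaning that $\gamma_t$ is uniform for every $t$. When $d=1$, an incompressible law of finite energy is balanced. Indeed, we can then write $\phi=\partial_xF$, and the left side of \eqref{eq:balance} is the mean of $F(1,\gamma_1)-F(0,\gamma_0)-\int_0^1\partial_tF(t,\gamma_t)\,dt$, which is zero.

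\begin{example}\label{ex:vortex}
Let $d\ge2$, and let $v\neq0$ be a smooth divergence-free field supported in the interior of $\Lambda$. The flow of $v$ from a uniform point is incompressible but not balanced. The equal mixture of the flows of $v$ and $-v$ is balanced.
\end{example}

We need a dual formula for $I$. For a step function $v:[0,1]\to\R^d$ and a smooth $\phi$, define
\[
G_{v,\phi}(\gamma)=\int_0^1v(t)\cdot d\gamma_t-\frac12\int_0^1|v(t)-\phi(t,\gamma_t)|^2\,dt .
\]
The first integral is a finite sum of increments of $\gamma$, so $G_{v,\phi}$ is bounded and Lipschitz for the supremum distance. For a finite nonempty set $V$ of step functions, let $G_{V,\phi}=\max_{v\in V}G_{v,\phi}$.

\begin{lemma}\label{le:dual}
If $\gamma_0$ is uniform under $\Pi$, then $I(\Pi)=\sup_{V,\phi}\langle\Pi,G_{V,\phi}\rangle$. Moreover, $I$ has compact sublevel sets.
\end{lemma}

\begin{proof}
If $\gamma\in H^1$, then
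\[
\sup_vG_{v,\phi}(\gamma)=\int_0^1\Big(\frac12|\dot\gamma_t|^2+\phi(t,\gamma_t)\cdot\dot\gamma_t\Big)dt .
\]
If $\gamma\notin H^1$, the supremum is infinite. To see this, take for $v$ half the derivative of a fine polygonal interpolation of $\gamma$. In both cases it is enough to use step functions with rational values and breakpoints. By monotone convergence, $\sup_V\langle\Pi,G_{V,\phi}\rangle$ is infinite if $\En(\Pi)=\infty$, and otherwise equals $\En(\Pi)$ plus the left side of \eqref{eq:balance}. Taking the supremum over $\phi$ proves the formula. It follows that $I$ is lower semicontinuous. Its sublevel sets are tight because bounded subsets of $H^1$ are precompact in $\C$.
\end{proof}

\subsection{Permutons and Brenier's action}
Now let $d=1$. A \emph{permuton} is a probability measure on $[0,1]^2$ with both marginals uniform. We call the first coordinate the label and the second the state. Permutons form a compact set in the weak topology, which on this set is metrized by
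\[
\dd(\mu,\nu)=\sup_{u,x\in[0,1]}\big|(\mu-\nu)\big((u,1]\times[0,x]\big)\big| .
\]
We read $\sigma\in S_N$ as the configuration with label $\sigma(x)$ at site $x$. Its permuton $\mu_\sigma$ spreads mass $1/N$ uniformly over each of the squares $[\frac{\sigma(x)-1}N,\frac{\sigma(x)}N]\times[\frac{x-1}N,\frac xN]$. Every permuton is the limit of $\mu_{\sigma_N}$ for some $\sigma_N\in S_N$; see \cite{HKMRS} for these facts. The \emph{height function}
\[
h_\sigma(u,x)=\#\{y\le x:\sigma(y)>u\},\qquad u,x\in\{0,\dots,N\},
\]
is the unnormalized label-state distribution function. In particular,
\begin{equation}\label{eq:hd}
|h_\sigma-h_\tau|\le N\,\dd(\mu_\sigma,\mu_\tau).
\end{equation}
Brenier's \emph{least action} \cite{Brenier89} of a permuton is
\begin{equation}\label{eq:action}
\A(\mu)=\inf\{I(\Pi):(\gamma_0,\gamma_1)\text{ has law }\mu\text{ under }\Pi\}.
\end{equation}

\section{Main results}\label{se:main}

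\begin{assumption}
We fix $d\ge1$ and a sequence $\lambda=\lambda_N$ with $\lambda/N\to\infty$ and $\lambda/N^2\to0$. We set
\[
\epsilon=\frac N\lambda,\qquad a_N=\frac{N^{d+2}}{\lambda}=\lambda\epsilon^2N^d .
\]
Thus $\epsilon\to0$ and $N^d=o(a_N)$.
\end{assumption}

\subsection{Large deviations}
The set of sites is $\Lambda_N=\{\frac1{2N},\frac3{2N},\dots,\frac{2N-1}{2N}\}^d$. A \emph{bond} in direction $k\in[d]$ is a pair $b=(b_-,b_+)$ of sites such that $N(b_+-b_-)$ is the $k$th basis vector. Its midpoint is $\bar b$, and $E_k$ is the set of these bonds. One particle starts at each site. Independently for each bond, the two particles on it are exchanged at rate $\lambda/2$.

Let $X^x_t$ be the position at time $t\in[0,1]$ of the particle started at $x$. Let $\widehat X^x\in\C$ interpolate $X^x$ linearly between its values at times $0$ and $1$ and at its jump times. The two paths differ by at most $1/N$. Define
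\[
\Pi^N=\frac1{N^d}\sum_{x\in\Lambda_N}\delta_{\widehat X^x}.
\]

\begin{theorem}[Trajectories]\label{th:ldp}
The sequence $\Pi^N$ satisfies the large deviation principle in $\P(\C)$ with speed $a_N$ and good rate function $I$. That is, for closed $F$ and open $O$,
\begin{align}
\limsup_{N\to\infty}a_N^{-1}\log\PP(\Pi^N\in F)&\le-\inf_FI,\label{eq:upper}\\
\liminf_{N\to\infty}a_N^{-1}\log\PP(\Pi^N\in O)&\ge-\inf_OI.\label{eq:lower}
\end{align}
\end{theorem}

\begin{remark}
By exponential equivalence, the theorem also holds for the paths $X^x$ in Skorokhod space. For $d=1$ and $\lambda=N^\alpha$, the bound \eqref{eq:upper} is due to \cite{KV}, as is \eqref{eq:lower} at regular Euler flows. Example \ref{ex:vortex} shows that for $d\ge2$ a smooth incompressible flow can have infinite rate.
\end{remark}

\subsection{The heat kernel on the symmetric group}
Let $s_x$ be the transposition of $x$ and $x+1$. Consider the walk on $S_N$ which starts at the identity and jumps from $\sigma$ to $\sigma s_x$ at rate $1/2$, for each $x\in[N-1]$. Let $p_t(\sigma)$ be the probability that it is at $\sigma$ at time $t$.

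\begin{theorem}[Single permutations]\label{th:heat}
The action $\A$ is finite and $\frac12$-H\"older continuous with respect to $\dd$. If $t=t_N$ satisfies $t/N\to\infty$ and $t\log N/N^2\to0$, then
\[
\lim_{N\to\infty}\ \max_{\sigma\in S_N}\Big|\frac t{N^3}\log p_t(\sigma)+\A(\mu_\sigma)\Big|=0 .
\]
\end{theorem}

Finiteness and continuity of the action have been studied by analytic methods \cite{Brenier89,AF,Baradat}; here they are by-products. Let $W_L(\sigma)$ be the number of words $(x_1,\dots,x_L)$ with $s_{x_1}\cdots s_{x_L}=\sigma$.

\begin{corollary}\label{co:words}
If $L/N^2\to\infty$ and $L\log N/N^3\to0$, then, uniformly over $\sigma\in S_N$ of sign $(-1)^L$,
\[
W_L(\sigma)=(N-1)^L\exp\Big(-\frac{N^4}{2L}\big(\A(\mu_\sigma)+o(1)\big)\Big).
\]
\end{corollary}

\begin{corollary}\label{co:bridge}
Let $d=1$ and $\lambda\log N/N^2\to0$, and suppose $\mu_{\sigma_N}\to\mu$. Condition the process to be in configuration $\sigma_N$ at time $1$. Then the distance from $\Pi^N$ to the set of minimizers in \eqref{eq:action} tends to zero in probability.
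\end{corollary}

\begin{remark}
The restriction $t\log N/N^2\to0$ cannot be removed from Theorem \ref{th:heat}. Since $p_t(\id)$ is a normalized trace, it increases when bonds are deleted. Cut the path into segments of $n=\lfloor N^{1/4}\rfloor$ sites. Each has spectral gap at least $c/n^2$ \cite{Wilson}, and hence return probability at most $2/n!$ when $t\ge N$ and $N$ is large. Thus $\log p_t(\id)\le-cN\log N$, whereas $\A(\mu_{\id})\to0$.
\end{remark}

We do not treat the endpoint scales $\lambda\asymp N$ and $\lambda\asymp N^2$, and we do not have an analogue of Theorem \ref{th:heat} for $d\ge2$.

\subsection{The label-state formulation}\label{se:labelstate}
We now describe the object behind the lower bound. A \emph{label-state flow} consists of smooth functions $\rho_u>0$ and smooth vector fields $v_u$ on $[0,1]\times\Lambda$, indexed by labels $u\in[K]$, such that
\begin{equation}\label{eq:flow}
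\begin{cases}
\ \partial_t\rho_u+\dv(\rho_uv_u)=0,\\
\ \sum_u\rho_u=1,\qquad\sum_u\rho_uv_u=0,\\
\ v_u^k(t,x)=0\ \text{ whenever }x^k\in\{0,1\}.
\end{cases}
\end{equation}
Here $\rho_u(t,x)$ is the joint density of label and state, and $v_u(t,x)$ is a feedback control. The energy of the flow is
\[
\En(\rho,v)=\frac12\sum_u\int_0^1\int_\Lambda\rho_u|v_u|^2\,dx\,dt .
\]

We will give each particle a label $u$ and bias its jumps according to $v_u$. A particle can advance only by displacing a neighbor, so the density $\varrho$ which results should formally solve
\[
\partial_t\varrho_u+\dv\Big(\varrho_u\Big(v_u-\sum_{u'}\varrho_{u'}v_{u'}\Big)\Big)=0 .
\]
This system is nonlinear and has no viscosity. But \eqref{eq:flow} says that $\rho$ is a smooth solution of it, and the relative entropy method will show that the particles follow this solution.

\subsection{Organization of the paper}
Section \ref{se:replace} proves a replacement lemma used for both bounds in Theorem \ref{th:ldp}. The upper bound is proved in Section \ref{se:upper} and the lower bound in Section \ref{se:lower}. Section \ref{se:heat} proves Theorem \ref{th:heat} and its corollaries, using only the statement of Theorem \ref{th:ldp}. Section \ref{se:example} works out the case of the reverse permutation.

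\section{Local averaging of labels}\label{se:replace}

A \emph{labelling} is a map $\eta:\Lambda_N\to[K]$. Let $\eta^b$ be the labelling with the two labels on the bond $b$ exchanged. For a probability measure $\mm$ on labellings, let
\[
\D_b(\mm)=\sum_\eta\Big(\sqrt{\mm(\eta^b)}-\sqrt{\mm(\eta)}\Big)^2,\qquad \D(\mm)=\sum_b\D_b(\mm).
\]
Given $\ell\ge2$, fix a family of disjoint cubes $B$ of $\ell^d$ sites which covers all but at most $d\ell N^{d-1}$ sites. For real functions $p=(p_u)_{u\in[K]}$ on $\Lambda$, set $\bar p_B(\eta)=\ell^{-d}\sum_{x\in B}p_{\eta(x)}(x)$.

\begin{lemma}\label{le:replace}
Suppose the functions $p_u$ and $q_u$ are bounded by $M$ and $M$-Lipschitz. Then, for every $k\in[d]$ and every $\mm$,
\begin{multline*}
\Big|\Big\langle\mm,\sum_{b\in E_k}p_{\eta(b_-)}(\bar b)\,q_{\eta(b_+)}(\bar b)-\ell^d\sum_B\bar p_B\bar q_B\Big\rangle\Big|\\
\le \frac{CN^d}\ell+C_\ell\big(N^{d-1}+N^{d/2}\D(\mm)^{1/2}\big).
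\end{multline*}
Here $C$ depends only on $(M,d)$, and $C_\ell$ only on $(M,d,\ell)$.
\end{lemma}

\begin{proof}
Discard the bonds which are not contained in a cube. In each cube, replace all spatial arguments of $p$ and $q$ by the center of the cube. The total error is at most $CN^d/\ell+C_\ell N^{d-1}$.

Let $F_B$ be the remaining sum over the $\ell^d-\ell^{d-1}$ bonds of $E_k$ in $B$. Any rearrangement $\tau$ of the labels in $B$ is a product of at most $C_\ell$ exchanges along bonds of $B$. By the Cauchy--Schwarz and triangle inequalities in $\ell^2$,
\[
|\langle\mm,F_B-F_B\circ\tau\rangle|\le2\|F_B\|_\infty\big\|\sqrt\mm-\sqrt\mm\circ\tau^{-1}\big\|_2\le C_\ell\Big(\sum_{b\subset B}\D_b(\mm)\Big)^{1/2}.
\]
Averaging over $\tau$ replaces each term of $F_B$ by the mean of $p_{\eta(y)}q_{\eta(z)}$ over distinct $y,z\in B$, which is $\bar p_B\bar q_B+O(\ell^{-d})$. The average of $F_B\circ\tau$ is therefore $\ell^d\bar p_B\bar q_B+O(\ell^{d-1})$. Sum over $B$ and use Cauchy--Schwarz again.
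\end{proof}

Given vector fields $(v_u)_{u\in[K]}$, we write in the next two sections
\begin{equation}\label{eq:w}
w_b(t,\eta)=v^k_{\eta(b_-)}(t,\bar b)-v^k_{\eta(b_+)}(t,\bar b),\qquad b\in E_k .
\end{equation}
Note that $w_b(t,\eta^b)=-w_b(t,\eta)$.

\section{The upper bound}\label{se:upper}

\subsection{Exponential moments}

\begin{proposition}\label{pr:moment}
For every finite set $V$ of step functions and every smooth $\phi$,
\[
\limsup_{N\to\infty}a_N^{-1}\log\E\exp\big(a_N\langle\Pi^N,G_{V,\phi}\rangle\big)\le0 .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} We first remove the maximum by adding labels. Write $V=\{v_1,\dots,v_K\}$. Give the particles independent uniform labels $U_x\in[K]$, independent of the dynamics, and let $\eta_t$ be the labelling at time $t$. Any one assignment of labels has probability $K^{-N^d}=e^{-o(a_N)}$. Replacing $\widehat X^x$ by $X^x$ changes the exponent by $O(a_N/N)$. It thus suffices to show that
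\[
\E\exp\Big(\frac{N^2}\lambda\sum_xG_{v_{U_x},\phi}(X^x)\Big)\le e^{o(a_N)} .
\]

Set $g_u(t,x)=v_u(t)-\phi(t,x)$. The exponent equals $Y_1$, where $Y$ starts at zero, jumps by $\epsilon w_b(t,\eta_{t-})$ when the bond $b$ rings, and otherwise decreases at rate
\[
R_t(\eta_t)=\frac{\lambda\epsilon^2}2\sum_x|g_{\eta_t(x)}(t,x)|^2 .
\]
Let $f_t(\eta)=\E[e^{Y_t};\eta_t=\eta]$. Then
\[
\partial_tf_t(\eta)=\frac\lambda2\sum_b\big(e^{-\epsilon w_b(t,\eta)}f_t(\eta^b)-f_t(\eta)\big)-R_t(\eta)f_t(\eta).
\]
Since $\|f_0\|_2=K^{-N^d/2}$, Cauchy--Schwarz gives $\E e^{Y_1}\le\|f_1\|_2/\|f_0\|_2$.

\smallskip\noindent\textbf{Step 2.} We now bound the growth of $\|f_t\|_2$. Let $\mm=f_t^2/\|f_t\|_2^2$. Multiply the equation by $f_t$, sum over $\eta$, and symmetrize each term under $\eta\mapsto\eta^b$. This turns $e^{-\epsilon w_b}$ into $\cosh(\epsilon w_b)$. Using $2f_t(\eta)f_t(\eta^b)\le f_t(\eta)^2+f_t(\eta^b)^2$, we get
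\begin{align*}
\frac d{dt}\log\|f_t\|_2&\le\Big\langle\mm,\frac\lambda2\sum_b\big(\cosh(\epsilon w_b)-1\big)-R_t\Big\rangle-\frac\lambda4\D(\mm)\\
&\le\lambda\epsilon^2\Big\langle\mm,\frac14\sum_bw_b^2-\frac12\sum_x|g_{\eta(x)}(t,x)|^2\Big\rangle+C\epsilon^2a_N-\frac\lambda4\D(\mm).
\end{align*}
The value of $w_b$ is unchanged if $v$ is replaced by $g$ in \eqref{eq:w}. Expand $w_b^2$ in this form. Each site lies on at most two bonds in each direction, so the function being integrated is at most
\[
-\frac12\sum_k\sum_{b\in E_k}g^k_{\eta(b_-)}(t,\bar b)\,g^k_{\eta(b_+)}(t,\bar b)+CN^{d-1}.
\]
Apply Lemma \ref{le:replace} with $p=q=g^k$, so that $\bar p_B\bar q_B\ge0$. Since
\[
C_\ell\lambda\epsilon^2N^{d/2}\D(\mm)^{1/2}-\tfrac\lambda4\D(\mm)\le C_\ell^2\epsilon^2a_N,
\]
we find that $\frac d{dt}\log\|f_t\|_2\le a_N(C/\ell+C_\ell/N+C_\ell\epsilon^2)$ for a.e.\ $t$. Integrate in time, and send $N\to\infty$ and then $\ell\to\infty$.
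\end{proof}

\subsection{Oscillation of trajectories}
Call a particle $x$ \emph{$(m,\delta)$-rough} if, for some $j\in\{0,\dots,m-1\}$ and some $t\in[\frac jm,\frac{j+1}m]$, a coordinate of $X^x_t-X^x_{j/m}$ exceeds $\delta$ in absolute value. Let $\mathcal R_{m,\delta}$ be the event that at least $\delta N^d$ particles are $(m,\delta)$-rough.

\begin{lemma}\label{le:rough}
We have $\limsup_Na_N^{-1}\log\PP(\mathcal R_{m,\delta})\le-m\delta^3/8$.
\end{lemma}

\begin{proof}
Let $(\alpha_x(t))_x$ be predictable $\R^d$-valued processes bounded by a constant $M$. When a bond $b\in E_k$ rings, the process $\frac{N^2}\lambda\sum_x\int\alpha_x\cdot dX^x$ jumps by $\epsilon\omega_b$, where $\omega_b$ is the difference of $\alpha^k$ between the particles at $b_-$ and $b_+$. The sum of the $\omega_b$ telescopes along lattice lines, so $|\sum_b\omega_b|\le2dMN^{d-1}$. Also $\sum_b\omega_b^2\le4\sum_x|\alpha_x|^2$. For large $N$, the bound $e^y-1\le y+y^2$ on $[-1,1]$ gives
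\[
\frac\lambda2\sum_b(e^{\epsilon\omega_b}-1)\le dMN^d+\frac{2N^2}\lambda\sum_x|\alpha_x|^2 .
\]
The exponential martingale of this jump process therefore yields
\begin{equation}\label{eq:crude}
\E\exp\Big(\frac{N^2}\lambda\sum_x\Big[\int_0^1\alpha_x\cdot dX^x-2\int_0^1|\alpha_x|^2dt\Big]\Big)\le e^{dMN^d}.
\end{equation}

Fix an assignment to each particle of either a blank label or a pair $(j,\theta)$, where $0\le j<m$ and $\theta$ is a signed basis vector. For a blank particle, set $\alpha_x=0$. For the others, set $\alpha_x=M\theta$ from time $j/m$ until the first time that $\theta\cdot(X^x_t-X^x_{j/m})>\delta$, or until time $(j+1)/m$ if that comes first. Set $\alpha_x=0$ at all other times, and take $M=m\delta/4$.

On $\mathcal R_{m,\delta}$, there is an assignment with at least $\delta N^d$ nonblank particles, all of which reach their threshold. Each of them contributes at least $M\delta-2M^2/m=m\delta^2/8$ to the sum in \eqref{eq:crude}. There are $(2dm+1)^{N^d}=e^{o(a_N)}$ assignments, so Markov's inequality and a union bound finish the proof.
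\end{proof}

\subsection{Proof of the upper bound}
Let $F$ be closed, and let $-r$ be the left side of \eqref{eq:upper}. We may assume that $r<\infty$. Call a Borel set $S$ \emph{heavy} if $\limsup_Na_N^{-1}\log\PP(\Pi^N\in S)\ge-r$. If a finite union is heavy, then so is one of its members.

Fix $\delta>0$, and take $m$ with $m\delta^3/8>r$. Off $\mathcal R_{m,\delta}$, and for large $N$, the measure $\Pi^N$ is within $C\delta$ of a law on polygonal paths with breakpoints in $\frac1m\mathbb Z$. Here $C$ depends only on $d$. Such laws form a compact set. By Lemma \ref{le:rough}, there is thus a finite union of balls of radius $2C\delta$ whose complement is not heavy. So every heavy set has heavy subsets of arbitrarily small diameter.

Choose a decreasing sequence of heavy subsets of $F$ with diameters tending to zero. By completeness it converges to some $\Pi\in F$, and every neighborhood of $\Pi$ is heavy. The initial marginal of $\Pi^N$ is deterministic and converges to the uniform law, so the initial marginal of $\Pi$ is uniform. For any $(V,\phi)$ and $\delta>0$, apply Markov's inequality and Proposition \ref{pr:moment} to the neighborhood
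\[
\{\Pi':\langle\Pi',G_{V,\phi}\rangle>\langle\Pi,G_{V,\phi}\rangle-\delta\}.
\]
This gives $\langle\Pi,G_{V,\phi}\rangle\le r+\delta$. By Lemma \ref{le:dual}, $I(\Pi)\le r$, which proves \eqref{eq:upper}. \hfill\qedsymbol

\section{The lower bound}\label{se:lower}

\subsection{From path laws to label-state flows}

\begin{lemma}\label{le:smooth}
Let $\Pi$ be balanced, let $A_1,\dots,A_K$ be a Borel partition of $\C$, and let $0<\theta<1/2$. There is a label-state flow $(\rho,v)$ with the following properties.
\begin{enumerate}
\item $\En(\rho,v)\le\En(\Pi)$.
\item $\int_\Lambda\rho_u(t,x)\,dx=(1-\theta)\Pi(A_u)+\theta/K$.
\item $\rho_u(t,x)=\theta/K$, unless $|x-\gamma_s|\le\theta$ for some $\gamma\in A_u$ and $s\in[0,1]$ with $|s-t|\le\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $2^d$ coordinate sign changes $R$ act on the torus $\mathbb T=(\R/2\mathbb Z)^d$, with fundamental domain $\Lambda$. Let $\kappa$ be a smooth probability density on $\R\times\mathbb T$, invariant under each $R$ and supported in $\{|t|\le\theta,\ |x|\le\theta\}$. Extend paths to $\R$ by making them constant outside $[0,1]$. Define the smooth functions
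\begin{align*}
r_u(t,x)&=\sum_R\int_{A_u}\int_\R\kappa(t-s,x-R\gamma_s)\,ds\,\Pi(d\gamma),\\
j_u(t,x)&=\sum_R\int_{A_u}\int_\R\kappa(t-s,x-R\gamma_s)\,R\dot\gamma_s\,ds\,\Pi(d\gamma).
\end{align*}
Integrating $\frac d{ds}\kappa(t-s,x-R\gamma_s)$ over $s$ gives $\partial_tr_u+\dv j_u=0$. Incompressibility gives $\sum_ur_u=1$, and \eqref{eq:balance} gives $\sum_uj_u=0$. Moreover $j_u(t,Rx)=Rj_u(t,x)$, so $j_u^k$ vanishes when $x^k\in\{0,1\}$. Hence
\[
\rho_u=(1-\theta)r_u+\theta/K,\qquad v_u=(1-\theta)j_u/\rho_u
\]
satisfy \eqref{eq:flow}.

For fixed $t$ and $y$, the sum $\sum_R\int_\Lambda\kappa(t,x-Ry)\,dx$ equals $\int_{\mathbb T}\kappa(t,x)\,dx$. This gives (2). By Cauchy--Schwarz,
\[
\rho_u|v_u|^2\le\sum_R\int_{A_u}\int_\R\kappa(t-s,x-R\gamma_s)\,|\dot\gamma_s|^2\,ds\,\Pi(d\gamma),
\]
and integrating and summing over $u$ gives (1). Finally, the folding map $\mathbb T\to\Lambda$ is $1$-Lipschitz and sends $R\gamma_s$ to $\gamma_s$, which gives (3).
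\end{proof}

\subsection{Assigning the controls to particles}
Fix a label-state flow $(\rho,v)$. Let $\nn_t$ be the product measure on labellings under which $\eta(x)=u$ with probability $\rho_u(t,x)$. We enlarge $\PP$ by giving the particles labels $(U_x)_x$ with law $\nn_0$, independent of the dynamics. Labels travel with the particles, and $\eta_t$ is again the labelling at time $t$.

Let $\QQ$ be the law with the same initial labels, under which the bond $b$ rings at rate
\[
c_b(t,\eta)=\frac\lambda2\big(1+\epsilon w_b(t,\eta)\big).
\]
These rates are positive for large $N$. Let $\mm_t$ be the law of $\eta_t$ under $\QQ$. It has full support, because $\nn_0$ does.

\begin{proposition}\label{pr:track}
We have $\sup_{t\in[0,1]}H(\mm_t\,|\,\nn_t)=o(N^d)$, and
\[
H(\QQ\,|\,\PP)=a_N\big(\En(\rho,v)+o(1)\big).
\]
\end{proposition}

\begin{proof}
Constants may depend on $(\rho,v)$, and all error terms are uniform in $(t,\eta)$.

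\smallskip\noindent\textbf{Step 1.} We first show that
\begin{equation}\label{eq:dirichlet}
\int_0^1\D(\mm_t)\,dt=o(N^d).
\end{equation}
By the forward equation and the inequality $\log y\le2(\sqrt y-1)$,
\begin{align*}
\frac d{dt}\sum_\eta\mm_t(\eta)\log\mm_t(\eta)&\le2\sum_{b,\eta}c_b(t,\eta)\sqrt{\mm_t(\eta)}\Big(\sqrt{\mm_t(\eta^b)}-\sqrt{\mm_t(\eta)}\Big)\\
&\le-\frac\lambda2\D(\mm_t)+C\lambda\epsilon\sum_b\D_b(\mm_t)^{1/2}\\
&\le-\frac\lambda4\D(\mm_t)+C\lambda\epsilon^2N^d .
\end{align*}
The sum being differentiated lies in $[-N^d\log K,0]$. So the integral in \eqref{eq:dirichlet} is at most $CN^d(\lambda^{-1}+\epsilon^2)$.

\smallskip\noindent\textbf{Step 2.} Write $H_t=H(\mm_t\,|\,\nn_t)$ and $\psi_u=\log\rho_u$. The generator $L_t$ of $\eta_t$ satisfies $fL_t\log f\le L_tf$ for positive $f$. Taking $f=\mm_t/\nn_t$ gives Yau's inequality $\frac d{dt}H_t\le\langle\mm_t,\Theta_t\rangle$, where
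\[
\Theta_t(\eta)=\sum_b\Big(c_b(t,\eta^b)\frac{\nn_t(\eta^b)}{\nn_t(\eta)}-c_b(t,\eta)\Big)-\sum_x\partial_t\psi_{\eta(x)}(t,x).
\]
We claim that
\begin{equation}\label{eq:theta}
\Theta_t(\eta)=\frac12\sum_k\sum_{b\in E_k}\Big(v^k_{\eta(b_-)}\partial_k\psi_{\eta(b_+)}+v^k_{\eta(b_+)}\partial_k\psi_{\eta(b_-)}\Big)(t,\bar b)+o(N^d).
\end{equation}

For $b\in E_k$, set
\[
\Delta_b=\log\frac{\nn_t(\eta^b)}{\nn_t(\eta)}=\frac1N\big(\partial_k\psi_{\eta(b_-)}-\partial_k\psi_{\eta(b_+)}\big)(t,\bar b)+O(N^{-2}).
\]
Since $\lambda\epsilon=N$, the term of $\Theta_t$ indexed by $b$ is
\[
\frac\lambda2\big(e^{\Delta_b}-1\big)-\frac N2w_b\big(e^{\Delta_b}+1\big)=\frac\lambda2\Delta_b-Nw_b-\frac N2w_b\Delta_b+O(\lambda N^{-2}+N^{-1}).
\]
The error terms sum to $o(N^d)$. We sum the three main terms in turn.

First, $\sum_b\Delta_b=\sum_x\sum_{y\sim x}(\psi_{\eta(x)}(t,y)-\psi_{\eta(x)}(t,x))$. The inner sum is $O(N^{-2})$ at interior sites and $O(N^{-1})$ at boundary sites. Hence $\lambda\sum_b\Delta_b=O(\lambda N^{d-2})=o(N^d)$.

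Second, regroup $\sum_bw_b$ by sites. A bond missing at the boundary would have its midpoint on a face of $\Lambda$, where the relevant coordinate of $v_u$ vanishes. Hence
\[
N\sum_bw_b=\sum_x\dv v_{\eta(x)}(t,x)+O(N^{d-1}).
\]

Third, expand the product in $\frac N2\sum_bw_b\Delta_b$. The terms which involve only one label add up to $\sum_x(v_{\eta(x)}\cdot\nabla\psi_{\eta(x)})(t,x)+O(N^{d-1})$. The cross terms give the negative of the sum in \eqref{eq:theta}.

The continuity equation says that $\partial_t\psi_u+v_u\cdot\nabla\psi_u+\dv v_u=0$. All the sums over sites therefore cancel, which proves \eqref{eq:theta}.

\smallskip\noindent\textbf{Step 3.} Apply Lemma \ref{le:replace} to \eqref{eq:theta}. Each of the resulting products $\bar p_B\bar q_B$ is at most $\bar p_B^2+\bar q_B^2$, where $p$ and $q$ are among the functions $v^k(t,\cdot)$ and $\partial_k\psi(t,\cdot)$. By \eqref{eq:flow},
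\[
\sum_u\rho_uv^k_u=0,\qquad\sum_u\rho_u\partial_k\psi_u=\partial_k\sum_u\rho_u=0 .
\]
So under $\nn_t$, each $\bar p_B$ is an average of $\ell^d$ independent, bounded, centered variables. By Hoeffding's inequality, $\langle\nn_t,\exp(c\ell^d\bar p_B^2)\rangle\le2$ for some $c>0$ which does not depend on $\ell$. Different cubes are independent under $\nn_t$, so \eqref{eq:entropy} gives
\[
\Big\langle\mm_t,\ell^d\sum_B\bar p_B^2\Big\rangle\le C\big(H_t+N^d\ell^{-d}\big).
\]
Altogether, for each fixed $\ell$,
\[
\frac d{dt}H_t\le CH_t+\frac{CN^d}\ell+C_\ell N^{d/2}\D(\mm_t)^{1/2}+o(N^d),
\]
with $C$ independent of $\ell$. Since $H_0=0$, Gronwall's inequality and \eqref{eq:dirichlet} give $\limsup_NN^{-d}\sup_tH_t\le C/\ell$. Sending $\ell\to\infty$ proves the first claim.

\smallskip\noindent\textbf{Step 4.} Suppose that a function $F$ of the labelling changes by at most $M$ when one label is changed. The bounded differences inequality gives
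\[
\log\big\langle\nn_t,e^{s|F-\langle\nn_t,F\rangle|}\big\rangle\le\log2+s^2M^2N^d/8,\qquad s>0.
\]
Apply \eqref{eq:entropy} and optimize over $s$ to obtain
\begin{equation}\label{eq:transfer}
\big\langle\mm_t,|F-\langle\nn_t,F\rangle|\big\rangle\le CM\sqrt{N^d(H_t+1)}=M\,o(N^d).
\end{equation}
With $\Phi(y)=y\log y-y+1$, the relative entropy of the two jump processes is
\[
H(\QQ\,|\,\PP)=\frac\lambda2\int_0^1\Big\langle\mm_t,\sum_b\Phi(1+\epsilon w_b)\Big\rangle dt=\frac{\lambda\epsilon^2}4\int_0^1\Big\langle\mm_t,\sum_bw_b^2\Big\rangle dt+O(\epsilon a_N).
\]
By \eqref{eq:transfer}, we may replace $\mm_t$ by $\nn_t$ at a cost of $o(a_N)$. Since $\sum_u\rho_uv_u=0$, we have $\langle\nn_t,w_b^2\rangle=2\sum_u(\rho_u|v_u^k|^2)(t,\bar b)+O(1/N)$ for $b\in E_k$. Convergence of Riemann sums proves the second claim.
\end{proof}

\subsection{Proof of the lower bound}
Let $\Pi\in O$ be balanced, and let $0<\delta<1/2$. Choose a Borel partition $A_1,\dots,A_K$ of $\C$ and paths $\gamma^1,\dots,\gamma^K\in\C$, such that $\Pi(A_K)\le\delta$ and $A_u$ lies within distance $\delta$ of $\gamma^u$ for each $u<K$. Choose $m$ so large that $m\delta^3/8>\En(\Pi)+1$, and so that each $\gamma^u$ varies by at most $\delta$ on time intervals of length $1/m$.

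Let $(\rho,v)$ be given by Lemma \ref{le:smooth} with $\theta=\delta/(m+1)$. Then $\rho_u(t,x)=\theta/K$ whenever $u<K$ and $|x-\gamma^u_t|>3\delta$. Let $S$ be the event on which both of the following hold:
\begin{enumerate}
\item[(a)] $\sum_u\big|N^{-d}\#\{x:U_x=u\}-\Pi(A_u)\big|\le3\theta$.
\item[(b)] For each $t\in\{0,\frac1m,\dots,1\}$, at most $2\theta N^d$ particles satisfy both $U_x<K$ and $|X^x_t-\gamma^{U_x}_t|>3\delta$.
\end{enumerate}
By Lemma \ref{le:smooth}(2) and the law of large numbers, (a) has $\QQ$-probability tending to one. The count in (b) is a function of $\eta_t$, and its mean under $\nn_t$ is at most $\theta N^d$. Hence \eqref{eq:transfer} gives $\QQ(S)\to1$. By \eqref{eq:entropy}, applied to the function $1_S\log(1/\PP(S))$, and by Proposition \ref{pr:track},
\[
\log\PP(S)\ge-\frac{H(\QQ\,|\,\PP)+\log2}{\QQ(S)}\ge-a_N\big(\En(\Pi)+o(1)\big).
\]
By Lemma \ref{le:rough} and the choice of $m$, the same bound holds for $S\setminus\mathcal R_{m,\delta}$.

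On this last event, all but $7\delta N^d$ particles stay within $(4+\sqrt d)\delta$ of $\gamma^{U_x}$ at all times. Together with (a), this puts $\Pi^N$ within $C\delta+1/N$ of $\sum_u\Pi(A_u)\delta_{\gamma^u}$, and the latter measure is within $C\delta$ of $\Pi$. Here $C$ depends only on $d$. If $\delta$ is small and $N$ is large, we conclude that $\Pi^N\in O$. This proves \eqref{eq:lower} and completes the proof of Theorem \ref{th:ldp}. \hfill\qedsymbol

\section{Heat kernel asymptotics}\label{se:heat}

In this section $d=1$, and sites are numbered $1,\dots,N$. We use the elementary relations $p_t(\sigma)=p_t(\sigma^{-1})$ and $p_{t+s}(\sigma z)\ge p_t(\sigma)p_s(z)$.

\subsection{Monotonicity}
Sorting the labels at sites $x$ and $x+1$ changes the height function only at $x$. Suppressing $u$, the new value is
\begin{equation}\label{eq:sort}
\min\{h(x-1)+1,\,h(x+1)\}\quad\text{or}\quad\max\{h(x-1),\,h(x+1)-1\},
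\end{equation}
according as the pair is put in decreasing or increasing order. Both updates are monotone in $h$.

The walk can be realized by applying each of the two sorts on each bond at rate $1/2$. If we use the same clocks for two starting points, the order of their height functions is preserved. The identity has the smallest height function, and $p_t(\sigma)$ is also the probability of being at the identity when starting from $\sigma$. This gives the known fact (cf.\ \cite{Lacoin}) that
\begin{equation}\label{eq:monotone}
h_\tau\le h_\sigma\quad\Longrightarrow\quad p_t(\tau)\ge p_t(\sigma).
\end{equation}

\subsection{A Harnack inequality}
Throughout this subsection, $C$ is a universal constant, $m\in[N]$, and $16N\le s\le N^2/\log N$.

\begin{lemma}\label{le:band}
If $z\in S_N$ satisfies $z(x)\le x+m$ for all $x$, then
\[
p_s(z)\ge\exp\big(-CmN^2/s-CN\log N\big).
\]
\end{lemma}

\begin{proof}
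\textbf{Step 1.} Let $T$ be the set of $\sigma\in S_N$ which have labels $1,2,\dots,m$ at sites $N,N-1,\dots,N-m+1$, in that order. We check that $h_z\le h_\sigma$ for every $\sigma\in T$. If $x\le N-m$, the first $x$ entries of $z$ are at most $x+m$, while those of $\sigma$ exceed $m$. Hence
\[
h_z(u,x)\le\min\{x,(x+m-u)^+\}\le h_\sigma(u,x).
\]
If $x>N-m$, the first $x$ entries of $\sigma$ are the $x$ largest labels, so $h_\sigma(u,x)$ is as large as possible. By \eqref{eq:monotone}, $p_s(z)\ge p_s(T)/N!$, where $p_s(T)=\sum_{\sigma\in T}p_s(\sigma)$.

Now merge all labels greater than $m$ into one. The result is a Markov chain with a symmetric kernel $\tilde p$ and at most $N!$ states. Let $\xi_1$ be the image of the identity, and let $\xi_2$ be the common image of the elements of $T$. With $r=s/2$,
\begin{equation}\label{eq:halves}
p_s(T)=\sum_\xi\tilde p_r(\xi_1,\xi)\,\tilde p_r(\xi_2,\xi).
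\end{equation}

\smallskip\noindent\textbf{Step 2.} Let $\beta=8N/r\le1$. Bias the merged chain by sorting each bond increasingly at rate $e^\beta/2$ and decreasingly at rate $e^{-\beta}/2$. Let $q_i$ be its law at time $r$ when started from $\xi_i$. At most $2m$ bonds carry distinct labels at any time. Comparing the laws of the paths, we find
\[
H\big(q_i\,|\,\tilde p_r(\xi_i,\cdot)\big)\le Cmr\beta^2\le H_*:=CmN^2/s .
\]

We claim that $\sum_\xi\min\{q_1(\xi),q_2(\xi)\}\ge3/4$. Run both biased chains with the same clocks. Their height functions, defined for $u\in[m]$, determine their states and satisfy $h^1\le h^2$ at all times. Fix $u$, and set $Z(x)=\exp(\beta(2h(u,x)-x))$, which lies in $[e^{-\beta N},e^{\beta N}]$. For $0<x<N$, the generator applied to $Z(x)$ gives $Z(x)\sinh\beta$ at a local minimum of $Z$, gives $-Z(x)\sinh\beta$ at a local maximum, and gives zero elsewhere. In all three cases the result equals
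\[
\tfrac12\big(Z(x-1)+Z(x+1)\big)-Z(x)\cosh\beta .
\]
The function $\E[Z^2_t(x)-Z^1_t(x)]$, where superscripts indicate the chain, solves the corresponding linear equation and vanishes at $x=0,N$. By the maximum principle, it is at most $e^{\beta N-r\beta^2/2}$ at time $r$. If the two heights differ at $(u,x)$, then $Z^2(x)-Z^1(x)\ge2\beta e^{-\beta N}$. A union bound over $(u,x)$ shows that the chains disagree at time $r$ with probability at most
\[
\frac{N^2}{2\beta}e^{2\beta N-r\beta^2/2}=\frac{Nr}{16}e^{-16N^2/r}\le\frac14 .
\]
This proves the claim.

\smallskip\noindent\textbf{Step 3.} For probability vectors $q$ and $p$, we have $\sum q\log^+(q/p)\le H(q\,|\,p)+1$. So, outside a set of $q_i$-measure at most $1/8$,
\[
\tilde p_r(\xi_i,\xi)\ge e^{-8(H_*+1)}q_i(\xi).
\]
The set of $\xi$ where this holds for both $i$ has mass at least $1/2$ under $\min\{q_1,q_2\}$. Restrict \eqref{eq:halves} to this set and use Cauchy--Schwarz to get $p_s(T)\ge e^{-16(H_*+1)}/(4\,N!)$.
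\end{proof}

\begin{proposition}\label{pr:harnack}
If $h_\tau\le h_\sigma+m$, then for all $t\ge0$,
\[
p_{t+2s}(\tau)\ge p_t(\sigma)\exp\big(-CmN^2/s-CN\log N\big).
\]
\end{proposition}

\begin{proof}
A \emph{forward sweep} sorts the bonds decreasingly, one at a time from left to right. A \emph{backward sweep} does the same from right to left. Fix $u$, and extend $h(x)=h(u,x)$ to $x>N$ by the value $h(N)=N-u$. By \eqref{eq:sort} and induction along the sweep, a forward sweep replaces $h(x)$ by $\min\{x,h(x+1)\}$. Similarly, for $x\ge1$, a backward sweep replaces it by $\min\{h(x-1)+1,N-u\}$.

Apply to $\sigma$ first $m$ forward sweeps and then $m$ backward sweeps. The resulting permutation $\sigma'$ satisfies
\[
h_{\sigma'}(u,x)=\min\{x,\ N-u,\ h_\sigma(u,x)+m\}\ge h_\tau(u,x).
\]
A forward sweep moves each entry left by at most one site, and a backward sweep moves each entry right by at most one site. Thus $\sigma'=\sigma z_1z_2$, where $z_1$ and $z_2^{-1}$ satisfy the hypothesis of Lemma \ref{le:band}. By \eqref{eq:monotone},
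\[
p_{t+2s}(\tau)\ge p_{t+2s}(\sigma')\ge p_t(\sigma)\,p_s(z_1)\,p_s(z_2^{-1}),
\]
and the lemma completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:heat}}
Apply Theorem \ref{th:ldp} with $\lambda=t$. The joint law of the endpoints under $\Pi^N$ is within $C/N$, in the distance $\W$, of the permuton of the final configuration. By the contraction principle and exponential equivalence \cite[Theorems 4.2.1 and 4.2.13]{DZ}, the law of $\mu_\sigma$ under $p_t$ satisfies the large deviation principle with speed $N^3/t$ and good rate function $\A$. Note also that $N\log N=o(N^3/t)$.

Suppose that $\tau_N\in S_N$ and $\mu_{\tau_N}\to\nu$, and set $A_N=-tN^{-3}\log p_t(\tau_N)$. We claim that, for every permuton $\mu$ and every $\theta\in(0,1/4]$,
\begin{equation}\label{eq:sandwich}
\A(\nu)\le\liminf_{N\to\infty}A_N\le\limsup_{N\to\infty}A_N\le\frac{\A(\mu)}{1-2\theta}+\frac C\theta\,\dd(\mu,\nu).
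\end{equation}
The first inequality follows from the upper bound on small closed balls around $\nu$ and the lower semicontinuity of $\A$.

For the last inequality, we may assume that $\A(\mu)<\infty$. Let $\delta>0$, and apply the lower bound at time $t'=(1-2\theta)t$ to the open ball of radius $\delta$ around $\mu$. This gives $\sigma_N\in S_N$ with $\dd(\mu_{\sigma_N},\mu)<\delta$ and
\[
p_{t'}(\sigma_N)\ge\frac1{N!}\exp\Big(-\frac{N^3}{t'}\big(\A(\mu)+o(1)\big)\Big).
\]
By \eqref{eq:hd}, for large $N$ we may apply Proposition \ref{pr:harnack} to $(\sigma_N,\tau_N)$, with $s=\theta t$ and $m=\min\{N,\lceil N(\dd(\mu,\nu)+2\delta)\rceil\}$. Send $N\to\infty$ and then $\delta\to0$ to get \eqref{eq:sandwich}.

Every permuton $\nu$ is the limit of some such sequence. Taking for $\mu$ the uniform measure on the diagonal, which has zero action, shows that $\A$ is bounded. Taking $\theta=\min\{1/4,\dd(\mu,\nu)^{1/2}\}$ then gives the H\"older continuity. Taking $\mu=\nu$ and $\theta\to0$ gives $A_N\to\A(\nu)$. The same argument applies along any subsequence, so compactness of the set of permutons and continuity of $\A$ give the uniform convergence. \hfill\qedsymbol

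\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{co:words}]
Let $q_L(\sigma)=(N-1)^{-L}W_L(\sigma)$ and $t=2L/(N-1)$, so that $N^3/t\sim N^4/(2L)$. The number of jumps by time $t$ is Poisson with mean $L$. Hence $q_L(\sigma)\le C\sqrt L\,p_t(\sigma)$, and Theorem \ref{th:heat} gives the upper bound.

For the lower bound, fix $\theta\in(0,1)$. The probability of more than $L$ jumps by time $(1-\theta)t$ is at most $e^{-c_\theta L}$. Since $N^4/L=o(L)$, Theorem \ref{th:heat} shows that this is at most $p_{(1-\theta)t}(\sigma)/2$, for all $\sigma$ and large $N$. So some $L'\le L$ satisfies $q_{L'}(\sigma)\ge p_{(1-\theta)t}(\sigma)/2$. The difference $L-L'$ is even, because of the sign of $\sigma$. A symmetric walk on $S_N$ has return probability at least $1/N!$ after an even number of steps, by Cauchy--Schwarz. Hence $q_L(\sigma)\ge q_{L'}(\sigma)/N!$. Apply Theorem \ref{th:heat} and send $\theta\to0$.
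\end{proof}

\begin{proof}[Proof of Corollary \ref{co:bridge}]
Fix $\delta>0$. Let $F_r$ be the closed set of laws which are at distance at least $\delta$ from all minimizers, and whose endpoint law is within $r$ of $\mu$ in the distance $\W$. Since $I$ has compact sublevel sets, $\inf_{F_r}I>\A(\mu)$ for some $r>0$. For large $N$, the conditional probability of being at distance at least $\delta$ from the minimizers is at most $\PP(\Pi^N\in F_r)/p_\lambda(\sigma_N)$. This tends to zero by Theorems \ref{th:ldp} and \ref{th:heat}.
\end{proof}

\section{An explicit example}\label{se:example}

We close with the reverse permutation $\sigma_N(x)=N+1-x$, whose permutons converge to the uniform measure $\mu$ on the antidiagonal. The solution of \eqref{eq:action} is known in this case \cite{Brenier89,RVV}, and we recall the short argument in our normalization.

If $\gamma_1=1-\gamma_0$, then $\gamma-\frac12$ is antiperiodic, and Wirtinger's inequality gives
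\[
\int_0^1|\dot\gamma_t|^2\,dt\ge\pi^2\int_0^1\big(\gamma_t-\tfrac12\big)^2dt .
\]
Under an incompressible law, the right side has mean $\pi^2/12$. Equality holds precisely for paths of the form
\[
\gamma_t=\tfrac12+\tfrac12(\zeta_1\cos\pi t+\zeta_2\sin\pi t).
\]
A law on such paths is incompressible if and only if every one-dimensional projection of $(\zeta_1,\zeta_2)$ is uniform on $[-1,1]$. By the theorems of Archimedes and Cram\'er--Wold, this holds exactly when $(\zeta_1,\zeta_2)$ has the law of two coordinates of a uniform point on the unit sphere in $\R^3$. So $\A(\mu)=\pi^2/24$, and this Archimedean process is the unique minimizer.

For $N^2\ll L\ll N^3/\log N$ with $L\equiv\binom N2\pmod2$, Corollary \ref{co:words} now gives
\[
W_L(\sigma_N)=(N-1)^L\exp\Big(-\Big(\frac{\pi^2}{48}+o(1)\Big)\frac{N^4}L\Big).
\]
For comparison, the Carne--Varopoulos bound \cite{Carne}, which uses only the graph distance $\binom N2$, gives an upper bound with $1/8$ in place of $\pi^2/48$. By Corollary \ref{co:bridge}, the trajectories of the process conditioned to end exactly at $\sigma_N$ converge to the Archimedean process. The corresponding statements in \cite{KV} prescribe the endpoint only up to a macroscopic error.

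\end{document}
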